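\documentclass{amsart}
\usepackage{amsmath, amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
 \newtheorem{theorem}{Theorem}[section]
 \newtheorem{lemma}[theorem]{Lemma}
 \newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\codim}{codim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}

\title[Multiplicities of short geodesics in moduli space]{A uniform bound for the multiplicities of short geodesics in moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We show that the number of shortest closed Teichm\"uller geodesics in the moduli space $\mathcal{M}_g$ is bounded independently of $g$, and so is the multiplicity of every length at most $L/g$, for fixed $L$.
More generally, we use unlikely intersections in tori to describe the rational linear relations with a given number of terms between such lengths, up to finitely many exceptions.
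\end{abstract}

\maketitle

\section{Introduction} \label{sec:Intro}

Let $\mathcal{M}_g$ be the moduli space of closed Riemann surfaces of genus $g \ge 2$, with the Teichm\"uller metric.
Its closed geodesics correspond to the conjugacy classes of pseudo-Anosov elements of the mapping class group $\Mod_g$, and the length of a geodesic is the logarithm of the stretch factor.
Penner \cite{Penner} proved that the shortest length has order of magnitude $1/g$.
Farb, Leininger and Margalit \cite{FLM} showed that the geodesics of length at most $L/g$, in all genera together, come from the fibrations of finitely many $3$-manifolds.
Agol \cite{Agol-veering} gave a second proof.

Much less is known about how often a length occurs.
For fixed $g$ the multiplicities in the whole length spectrum are unbounded, see \cite[\S 7]{Farb}.
Leininger and Margalit \cite{LM} bounded the number of geodesics of length at most $L/g$ by a polynomial in $g$.
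We know of no better bound for their multiplicities, even for the shortest length.
Infinite families of coincidences do exist: Kin, Kojima and Takasawa \cite{KKT} found linear maps between the fibered cones of different manifolds which preserve the entropy.

Farb \cite[\S 7]{Farb} asked whether the shortest geodesic of $\mathcal{M}_g$ is unique.
He also asked whether the simple closed geodesics have bounded multiplicities, and how such a bound would depend on $g$.
The shortest geodesics were determined for $g=2$ by Lanneau and Thiffeault \cite{LT}.

We settle the problem of the dependence on $g$ for short geodesics, simple or not.
The multiplicity of a length at most $L/g$ is bounded in terms of $L$ alone, so the number of shortest geodesics of $\mathcal{M}_g$ is bounded by an absolute constant.
The same holds if we count together all short geodesics with commensurable lengths, or with isomorphic trace fields.
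The reason is that every coincidence comes from one of finitely many linear maps preserving the entropy.
We also show that for each $k \ge 3$ there are only finitely many minimal linear relations between $k$ short lengths.
We do not compute the constants, and we do not decide uniqueness or treat long simple geodesics.

The arithmetic input comes from the work of Bombieri, Masser and Zannier \cite{BMZ-anomalous, BMZ-plane}.
Jeon \cite{Jeon} has applied that work to a related problem, on the core geodesics of hyperbolic Dehn fillings.
Our statement on minimal relations is an analogue of a theorem of Pila and Tsimerman \cite{PT} on singular moduli.

Section \ref{sec:Results} contains the precise statements.
The tools are collected in section \ref{sec:Prelim}, and the theorems are proved in section \ref{sec:Proofs}.
Section \ref{sec:Optimality} shows that the dependence on $L$ cannot be removed.

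\section{Results} \label{sec:Results}

By a closed geodesic of $\mathcal{M}_g$ we mean the conjugacy class of a pseudo-Anosov element $\phi \in \Mod_g$.
Its length is $\ell(\phi) = \log \lambda(\phi)$, where $\lambda(\phi)$ is the stretch factor.
We begin with the simplest form of the result.

\begin{theorem} \label{thm:geodesics}
For every $L>0$ there is a constant $C$ with the following property.
For all $g \ge 2$ and all $t \le L/g$, the space $\mathcal{M}_g$ has at most $C$ closed geodesics of length $t$.
In particular, the number of shortest closed geodesics of $\mathcal{M}_g$ is bounded by an absolute constant.
\end{theorem}

The full statement allows punctures, and treats all surfaces at once.
For $P>1$ consider the orientation preserving pseudo-Anosov homeomorphisms $\phi \colon S \to S$ with
\[
\lambda(\phi)^{|\chi(S)|} \le P,
\]
where $S$ is any connected orientable surface of finite type with $\chi(S)<0$.
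Let $\Psi_P$ be the set of these maps up to topological conjugacy.
The trace field of $\phi$ is $\Q(\lambda(\phi)+\lambda(\phi)^{-1})$.
We call $k$ real numbers \emph{minimally dependent} if they are linearly dependent over $\Q$, but any $k-1$ of them are independent.

\begin{theorem} \label{thm:main}
For every $P>1$ there is a constant $C(P)$ such that the following hold.
\begin{itemize}
\item[(a)]
For every $t>0$, at most $C(P)$ elements $\phi \in \Psi_P$ satisfy $\ell(\phi) \in \Q t$.
\item[(b)]
For every number field $K$, at most $C(P)$ elements of $\Psi_P$ have trace field isomorphic to $K$.
\item[(c)]
For every $k \ge 3$ there are only finitely many $(\phi_1, \dotsc, \phi_k) \in \Psi_P^k$ such that $\ell(\phi_1), \dotsc, \ell(\phi_k)$ are minimally dependent.
\end{itemize}
\end{theorem}

By (c), after removing from $\Psi_P$ a finite set depending on $k$, any $k$ pairwise incommensurable lengths are linearly independent over $\Q$.

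The relations with two terms are described by the next theorem.
Let $M$ and $M'$ be orientable hyperbolic $3$-manifolds of finite volume, possibly equal.
Let $\mathcal{C} \subseteq H^1(M,\R)$ and $\mathcal{C}' \subseteq H^1(M',\R)$ be open fibered cones, with entropy functions $\ell$ and $\ell'$ (see section \ref{sec:Prelim}).

\begin{theorem} \label{thm:linear}
There are finitely many rational subspaces $U_j \subseteq H^1(M,\R)$ and injective rational linear maps $A_j \colon U_j \to H^1(M',\R)$ with the following property.
Two rational classes $\alpha \in \mathcal{C}$ and $\alpha' \in \mathcal{C}'$ satisfy $\ell(\alpha) = \ell'(\alpha')$ if and only if $\alpha \in U_j$ and $\alpha' = A_j \alpha$ for some $j$.
\end{theorem}

Theorem \ref{thm:geodesics} follows from Theorem \ref{thm:main}(a) with $P = e^{2L}$.
Indeed, an element of $\Psi_P$ gives at most two conjugacy classes in $\Mod_g$, one for each orientation of the surface, and the shortest length is at most $(\log 11)/g$ by \cite{Penner}.
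The rest of the proof has three steps.
We first prove Theorem \ref{thm:linear}, then deduce parts (a) and (b) of Theorem \ref{thm:main}, and lastly prove part (c).

\section{Preliminaries} \label{sec:Prelim}

Let $E$ be a finite dimensional real vector space with a lattice $E_\Z$.
We write $T_E = E_\Z \otimes \C^\times$ for the associated algebraic torus.
The map $\exp \colon E \to T_E$ is injective.
A rational subspace $V \subseteq E$ defines a subtorus $T_V$.
For $\alpha \in E_\Z$ and $s \in \R$ we have $\exp(s\alpha) = \tau^\alpha$ with $\tau = e^s$, where $\tau^\alpha = (\tau^{\alpha_1}, \dotsc, \tau^{\alpha_n})$ in a basis of $E_\Z$.

We denote by $h$ the absolute logarithmic Weil height.
The height of an algebraic point of a torus is the sum of the heights of its coordinates.
Boundedness of the height does not depend on the coordinates, and it is preserved by homomorphisms.

We now recall the facts we need about fibrations.
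Let $M$ be an orientable hyperbolic $3$-manifold of finite volume, and put $E = H^1(M,\R)$ and $E_\Z = H^1(M,\Z)$.
By Thurston \cite{Thurston}, the classes of the fibrations $M \to S^1$ with connected fiber are the primitive integral points of finitely many open convex cones in $E$, called the fibered cones.
Such a class $\alpha$ determines its pseudo-Anosov monodromy $\phi_\alpha$ up to conjugacy, and the Euler characteristic of the fiber is linear on each cone.

\begin{proposition}[Fried, Matsumoto, McMullen] \label{prop:entropy}
For each fibered cone $\mathcal{C}$ there are a function $\ell \colon \mathcal{C} \to (0,\infty)$ and a Laurent polynomial $\Theta$ on $T_E$ with integer coefficients, such that $\ell(\alpha) = \ell(\phi_\alpha)$ for primitive integral $\alpha \in \mathcal{C}$, and
\begin{itemize}
\item[(E1)] $\ell$ is real analytic and homogeneous of degree $-1$;
\item[(E2)] $\ell$ is not constant on any line segment of positive length;
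\item[(E3)] for all $\alpha \in \mathcal{C}$, the largest real zero of $s \mapsto \Theta(\exp(s\alpha))$ is $\ell(\alpha)$.
\end{itemize}
\end{proposition}

Here $\ell$ is the entropy function and $\Theta$ is the Teichm\"uller polynomial, see \cite[\S 5]{McMullen} and the earlier papers \cite{Fried-flow, Matsumoto}.
Property (E2) follows from homogeneity and the strict concavity of $1/\ell$ on the fibered face.

Put $\Sigma = \{x \in \mathcal{C} : \ell(x) = 1\}$.
The ray through $\alpha \in \mathcal{C}$ meets $\Sigma$ exactly in the point $\ell(\alpha)\alpha$.
If a subspace $V$ meets $\mathcal{C}$, then $\Sigma \cap V$ is a connected real analytic hypersurface of $V$ by (E1), and $\Theta \circ \exp$ does not vanish identically on $V$ by (E3).

\begin{lemma} \label{lemma:factor}
Let $E'$ be another space with a lattice, possibly zero, and regard $\ell$ and $\Theta$ as functions on $\mathcal{C} \times E'$ and $T_{E \oplus E'}$.
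Let $V \subseteq E \oplus E'$ be a rational subspace which meets $\mathcal{C} \times E'$.
Then there is an irreducible Laurent polynomial $G \in \Qbar[T_V]$ such that for all $v \in V \cap (\mathcal{C} \times E')$ the largest real zero of $s \mapsto G(\exp(sv))$ is $\ell(v)$.
\end{lemma}
\begin{proof}
The restriction of $\Theta$ to $T_V$ is nonzero, and it vanishes at all the points $\exp(\ell(v)v)$.
The real analytic functions on the convex open subset $V \cap (\mathcal{C} \times E')$ of $V$ form an integral domain.
Hence one irreducible factor $G$ vanishes at all these points.
Every zero of $G$ is a zero of $\Theta$, so the claim follows from (E3).
\end{proof}

For $\phi \in \Psi_P$ let $\phi^\circ$ be the restriction of $\phi$ to the complement of the singularities of its invariant foliations.
It is pseudo-Anosov with the same stretch factor.

\begin{proposition}[{\cite[Theorem 1.1]{FLM}}] \label{prop:FLM}
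The mapping tori of the maps $\phi^\circ$ with $\phi \in \Psi_P$ fall into finitely many homeomorphism classes.
\end{proposition}

We turn to the arithmetic tools.
The first was conjectured by Schinzel and proved by Bombieri and Zannier.
It is a special case of \cite[Theorem 1.6]{BMZ-anomalous}.

\begin{proposition} \label{prop:BZ}
Let $G$ and $G'$ be coprime Laurent polynomials over $\Qbar$ in $n \ge 2$ variables.
There is a finite union of rational hyperplanes of $\R^n$ which contains every $\alpha \in \Z^n$ such that $G(\tau^\alpha) = G'(\tau^\alpha) = 0$ for some $\tau \in \C^\times$ which is not a root of unity.
\end{proposition}

For $n=1$ the conclusion is trivially true, since $G$ and $G'$ have no common zero.
The second tool is due to Amoroso and David \cite[Th\'eor\`eme 1.6]{AD}.

\begin{proposition} \label{prop:AD}
There are absolute constants $c, \kappa > 0$ such that multiplicatively independent elements $\lambda, \mu$ of a number field of degree at most $D$ satisfy
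\[
h(\lambda) h(\mu) \ge c D^{-1} (\log 3D)^{-\kappa}.
\]
\end{proposition}

The next lemma attaches a point of bounded height to each fibration.
Its last step is the gap principle for lacunary polynomials, as in \cite{Lenstra}.

\begin{lemma} \label{lemma:height}
For $\alpha \in \mathcal{C} \cap E_\Z$ the points $\exp(\ell(\alpha)\alpha)$ are algebraic, and their height is bounded.
\end{lemma}
\begin{proof}
Write $\lambda = e^{\ell(\alpha)}$, so that the point is $\lambda^\alpha$.
By (E3), $\lambda$ is a root of the nonzero Laurent polynomial $\Theta(X^\alpha) \in \Z[X^{\pm 1}]$, hence it is algebraic.

We bound the height for $\alpha$ in a rational subspace $V$ meeting $\mathcal{C}$, by induction on $\dim V$.
If $\dim V = 1$, there is only one point.
Let $\dim V \ge 2$, and take $G$ from Lemma \ref{lemma:factor} with $E' = 0$.
Write
\[
G(\exp y) = \sum_{m \in \mathcal{S}} c_m e^{m(y)},
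\]
where $\mathcal{S}$ is a finite set of integral linear forms on $V$ and all $c_m \neq 0$.

We claim that the differences of the elements of $\mathcal{S}$ span the dual of $V$.
Otherwise all $m \in \mathcal{S}$ take the same value at some $\beta \in V \setminus \{0\}$, and the zero set of $G \circ \exp$ is invariant under translation by $\R\beta$.
For $y \in \Sigma \cap V$ and small real $t$ we then have $G(\exp(y+t\beta)) = 0$, so $\ell(y+t\beta) \ge 1 = \ell(y)$.
Thus the derivative of $\ell$ in the direction $\beta$ vanishes on $\Sigma \cap V$, and by homogeneity on $\mathcal{C} \cap V$.
This contradicts (E2).
So, for a fixed norm on $V$, there is $c>0$ such that
\begin{equation} \label{eq:width}
\max_{m \in \mathcal{S}} m(\alpha) - \min_{m \in \mathcal{S}} m(\alpha) \ge c \|\alpha\| \qquad (\alpha \in V).
\end{equation}

For $\mathcal{A} \subseteq \mathcal{S}$ let $G_{\mathcal{A}}$ be the corresponding subsum of $G$.
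Whenever $G$ does not divide $G_{\mathcal{A}}$, the two are coprime, and Proposition \ref{prop:BZ} gives finitely many hyperplanes of $V$.
Add to these the hyperplanes $m = m'$ for distinct $m, m' \in \mathcal{S}$.
By the induction hypothesis we may assume that $\alpha$ lies on none of them.

By \eqref{eq:width}, two consecutive values $b < b+\gamma$ of the integers $m(\alpha)$ satisfy $\gamma \ge c\|\alpha\|/|\mathcal{S}|$.
Let $\mathcal{A} = \{m \in \mathcal{S} : m(\alpha) \le b\}$.
The width of a Newton polytope in the direction $\alpha$ is additive under multiplication, and it is smaller for $G_{\mathcal{A}}$ than for $G$.
So $G$ does not divide $G_{\mathcal{A}}$.
Since $G(\lambda^\alpha) = 0$ and $\lambda>1$, our assumption on $\alpha$ shows that
\[
\eta = \sum_{m \in \mathcal{A}} c_m \lambda^{m(\alpha)-b} = -\sum_{m \in \mathcal{S} \setminus \mathcal{A}} c_m \lambda^{m(\alpha)-b}
\]
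is nonzero.
Let $v$ be a place of a number field containing $\lambda$ and the $c_m$.
Put $B_v = \max_m |c_m|_v$ if $v$ is finite, and $B_v = \sum_m |c_m|_v$ otherwise.
The first sum gives $|\eta|_v \le B_v$ if $|\lambda|_v \ge 1$, and the second gives $|\eta|_v \le B_v |\lambda|_v^\gamma$ if $|\lambda|_v < 1$.
By the product formula, $\gamma h(\lambda)$ is bounded in terms of $G$.
Hence $\|\alpha\| h(\lambda)$ is bounded, and so is the height of $\lambda^\alpha$.
\end{proof}

Finally we need the Zilber--Pink statement for points of bounded height.
Let $Y$ be an irreducible subvariety of a torus $T$.
Let $\langle Y \rangle$ be the smallest algebraic subgroup containing $Y$, and let $H_Y$ be the smallest subtorus which has a translate containing $Y$.
Then $H_Y \subseteq \langle Y \rangle$.
Put
\[
\delta(Y) = \dim \langle Y \rangle - \dim Y, \qquad \delta_0(Y) = \dim H_Y - \dim Y.
\]
The \emph{rank} of a point $p$ is $\delta(\{p\})$.
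The difference $\delta(Y) - \delta_0(Y)$ is the rank of the group of values of those characters which are constant on $Y$.
Therefore
\begin{equation} \label{eq:defect}
\delta(Y') - \delta(Y) \le \delta_0(Y') - \delta_0(Y) \qquad \text{if } Y \subseteq Y'.
\end{equation}
We use two known facts about an irreducible subvariety $Z \subsetneq T$ defined over $\Qbar$.
\begin{itemize}
\item[(Z1)]
Consider the points of $Z(\Qbar)$ of rank less than $\codim Z$ and of height at most a given bound.
All but finitely many of them lie on an irreducible $Y \subseteq Z$ with $\dim Y > 0$ and $\delta(Y) < \codim Z$.
This is \cite[Lemma 8.1]{BMZ-plane}.
\item[(Z2)]
Consider the irreducible $Y \subseteq Z$ such that $\delta_0(Y') > \delta_0(Y)$ for every irreducible $Y'$ with $Y \subsetneq Y' \subseteq Z$.
Only finitely many subtori occur as $H_Y$ for such $Y$.
This consequence of Ax's theorem is \cite[Corollaire 3.7]{Poizat}.
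\end{itemize}
They combine by the argument with optimal subvarieties of Habegger and Pila \cite{HP}, which we include for completeness.

\begin{proposition} \label{prop:ZP}
Let $Z \subseteq T$ be irreducible, defined over $\Qbar$, and not contained in a proper algebraic subgroup.
Suppose that $Z$ has a Zariski dense set of algebraic points of bounded height and of rank at most $r$.
Then $\codim Z \le r$.
\end{proposition}
\begin{proof}
We use induction on $\dim T$, the case $\dim T = 0$ being trivial.
Suppose that $r < \codim Z$.
For each point $p$ of the dense set choose an irreducible $Y$ with $p \in Y \subseteq Z$, maximal subject to $\delta(Y) < \codim Z$.
The variety $Z$ is not a point, as that point would have rank $\codim Z$.
So by (Z1) we may assume that $\dim Y > 0$ for every $p$.

By maximality and \eqref{eq:defect}, each $Y$ is as in (Z2).
After passing to a dense subset, $H_Y$ is a fixed subtorus $H$ of positive dimension.
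Let $\pi \colon T \to T/H$ be the quotient map and $Z_1$ the closure of $\pi(Z)$.
Passing to a dense subset again, the fiber of $\pi|_Z$ through each $p$ has dimension $\dim Z - \dim Z_1$.
This fiber contains $Y$, and $\pi(p)$ lies in $\langle Y \rangle / H$.
So the rank of $\pi(p)$ is at most
\[
\delta(Y) + \dim Y - \dim H < \codim Z + \dim Z - \dim Z_1 - \dim H = \codim Z_1.
\]
The points $\pi(p)$ have bounded height and are dense in $Z_1$, which lies in no proper algebraic subgroup of $T/H$.
This contradicts the induction hypothesis.
\end{proof}

\section{Proof of the results} \label{sec:Proofs}

The first step is the proof of Theorem \ref{thm:linear}.
Put $E = H^1(M,\R)$, $E' = H^1(M',\R)$ and $\mathcal{D} = \mathcal{C} \times \mathcal{C}'$, and regard $\ell$ and $\ell'$ as functions on $\mathcal{D}$.
Call a rational subspace $W \subseteq E \oplus E'$ \emph{balanced} if it meets $\mathcal{D}$ and $\ell = \ell'$ on $W \cap \mathcal{D}$.
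We claim that for every rational subspace $V$, the rational points $v \in V \cap \mathcal{D}$ with $\ell(v) = \ell'(v)$ lie in finitely many balanced subspaces.

We use induction on $\dim V$, and we may assume that $V$ meets $\mathcal{D}$.
Let $G, G' \in \Qbar[T_V]$ be the irreducible polynomials given by Lemma \ref{lemma:factor} for $\ell$ and $\ell'$.
If they differ by a unit, then they have the same largest zero on every ray, so $V$ itself is balanced.
Otherwise they are coprime.
Scale a rational solution $v$ so that it is integral, and put $\tau = e^{\ell(v)} = e^{\ell'(v)} > 1$.
Then $G(\tau^v) = G'(\tau^v) = 0$.
By Proposition \ref{prop:BZ}, $v$ lies in one of finitely many rational hyperplanes of $V$, and the induction hypothesis applies to these.
This proves the claim.

Let $W$ be balanced and $(\alpha,\alpha') \in W \cap \mathcal{D}$.
If $(0,\beta) \in W$, then $\ell'(\alpha' + t\beta) = \ell(\alpha)$ for all small $t$, so $\beta = 0$ by (E2).
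In the same way $(\beta,0) \in W$ implies $\beta=0$.
Hence $W$ is the graph of an injective rational linear map defined on a rational subspace of $E$.
The claim for $V = E \oplus E'$ now gives Theorem \ref{thm:linear}.

\medskip

In the second step we prove parts (a) and (b) of Theorem \ref{thm:main}.
Let $\mathcal{C}_1, \dotsc, \mathcal{C}_N$ be all the fibered cones of the manifolds in Proposition \ref{prop:FLM}, with entropy functions $\ell_i$ and polynomials $\Theta_i$.
To each $\phi \in \Psi_P$ we assign an index $i$ and a primitive integral class $\alpha \in \mathcal{C}_i$ whose monodromy is conjugate to $\phi^\circ$.
Then $\ell(\phi) = \ell_i(\alpha)$.
The map $\phi$ is recovered from $\phi^\circ$ by filling in some orbits of punctures, and these orbits correspond to the cusps of the mapping torus.
So if each of our manifolds has at most $b$ cusps, then at most $2^b$ elements of $\Psi_P$ are assigned the same pair $(i,\alpha)$.
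It is therefore enough to count pairs.

Let $n_{ij}$ be the number of linear maps in Theorem \ref{thm:linear} for the cones $\mathcal{C}_i$ and $\mathcal{C}_j$.
Fix one pair $(i,\alpha)$ with $\ell_i(\alpha) \in \Q t$, if there is any.
For any pair $(j,\alpha')$ with the same property we have $\ell_j(\alpha') = r \ell_i(\alpha)$ with $r \in \Q_{>0}$, that is, $\ell_j(r\alpha') = \ell_i(\alpha)$.
So for each $j$ there are at most $n_{ij}$ possibilities for $r\alpha'$, and $r\alpha'$ determines the primitive class $\alpha'$.
This proves (a), with the constant $2^b \max_i \sum_j n_{ij}$.

For (b), let $B$ bound the sum of the absolute values of the coefficients of each $\Theta_i$.
The stretch factor $\lambda$ of $\phi \in \Psi_P$ is a root of the nonzero Laurent polynomial $\Theta_i(X^\alpha) \in \Z[X^{\pm 1}]$, whose Mahler measure is at most $B$.
Hence
\begin{equation} \label{eq:Mahler}
[\Q(\lambda):\Q] \, h(\lambda) \le \log B.
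\end{equation}
Let $\lambda$ and $\lambda'$ be the stretch factors of two elements of $\Psi_P$ whose trace fields are isomorphic to $K$, and let $D = [K:\Q]$.
Some conjugate $\mu$ of $\lambda'$ satisfies $\mu + \mu^{-1} \in \Q(\lambda + \lambda^{-1})$.
Then $[\Q(\lambda,\mu):\Q] \le 4D$, while \eqref{eq:Mahler} gives
\[
h(\lambda) h(\mu) \le (\log B)^2 D^{-2}.
\]
By Proposition \ref{prop:AD} there is $D_0$, depending only on $P$, such that $\lambda$ and $\mu$ are multiplicatively dependent if $D \ge D_0$.
In that case $\lambda^m = \mu^n$ with nonzero integers $m, n$, because neither number is a root of unity.
All conjugates of a stretch factor $\lambda$ have absolute value in $[\lambda^{-1}, \lambda]$, by \cite{Fried-growth}.
Taking the maximum of $\bigl|\log|z|\bigr|$ over the conjugates $z$ of $\lambda^m = \mu^n$, we get $|m| \log \lambda = |n| \log \lambda'$.
So (b) follows from (a) when $D \ge D_0$.
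For all fields with $D < D_0$ together, \eqref{eq:Mahler} and Northcott's theorem leave only finitely many values of $\lambda$, and we apply (a) to each of them.

\medskip

The third step is the proof of (c).
We may fix $k$ of our cones, repetitions being allowed.
Renumber them as $\mathcal{C}_i \subseteq E_i$ for $1 \le i \le k$, with data $\ell_i$, $\Theta_i$ and $\Sigma_i$.
Suppose that there are infinitely many tuples of primitive integral classes $\alpha_i \in \mathcal{C}_i$ for which the numbers $\ell_i(\alpha_i)$ are minimally dependent.
To each tuple we attach the point
\[
x = (\ell_1(\alpha_1)\alpha_1, \dotsc, \ell_k(\alpha_k)\alpha_k) \in \Sigma_1 \times \dotsb \times \Sigma_k.
\]
Distinct tuples give distinct points.
Up to a factor there is exactly one rational relation $\sum_i a_i \ell_i(\alpha_i) = 0$, and all its coefficients $a_i$ are nonzero.
So the smallest rational subspace containing $x$ is
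\[
R_x = \Bigl\{ (s_1\alpha_1, \dotsc, s_k\alpha_k) : s_i \in \R, \ \sum_i a_i s_i = 0 \Bigr\}.
\]
In particular $\exp(x)$ has rank $k-1$.
Its height is bounded by Lemma \ref{lemma:height}.

Let $Z$ be an irreducible component of positive dimension of the Zariski closure of the points $\exp(x)$.
Let $\mathcal{X}$ be the set of those $x$ with $\exp(x) \in Z$.
Then $\mathcal{X}$ is infinite and $\exp(\mathcal{X})$ is dense in $Z$.
Put $V = \sum_{x \in \mathcal{X}} R_x$, so that $Z \subseteq T_V$.
A character of $T_V$ which is trivial on $Z$ corresponds to a rational linear form vanishing on $\mathcal{X}$, and hence on $V$.
Thus $Z$ lies in no proper algebraic subgroup of $T_V$, and Proposition \ref{prop:ZP} gives
\begin{equation} \label{eq:dimZ}
\dim Z \ge \dim V - (k-1).
\end{equation}

Let $V_i$ be the projection of $V$ to $E_i$.
It is spanned by the classes $\alpha_i$ which occur in $\mathcal{X}$.
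Since $a_j \neq 0$, the space $R_x$ projects onto $\bigoplus_{i \neq j} \R\alpha_i$.
Summing over $\mathcal{X}$, we see that
\begin{equation} \label{eq:onto}
V \to \bigoplus_{i \neq j} V_i \quad \text{is surjective for every } j.
\end{equation}
Consider
\[
\mathcal{Y} = \{ (y_1, \dotsc, y_k) \in V : y_i \in \Sigma_i \text{ for all } i<k \}.
\]
By \eqref{eq:onto} with $j=k$, this is the product of $\prod_{i<k} (\Sigma_i \cap V_i)$ and a vector space.
So it is a connected real analytic manifold, and the Zariski closure $Z'$ of $\exp(\mathcal{Y})$ is irreducible.
We have $Z \subseteq Z'$, since $\mathcal{X} \subseteq \mathcal{Y}$.
On the other hand, $\Theta_1, \dotsc, \Theta_{k-1}$ vanish on $Z'$.
Each $\Theta_i$ is nonzero on $T_{V_i}$, so \eqref{eq:onto} gives $\dim Z' \le \dim V - (k-1)$.
By \eqref{eq:dimZ} we conclude that $Z' = Z$.
Since $\Theta_k$ vanishes on $Z$, it follows that
\[
\Theta_k(\exp y_k) = 0 \qquad \text{for all } y \in \mathcal{Y}.
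\]
The zero set of $\Theta_k \circ \exp$ has empty interior in $V_k$.
Therefore the projection $\mathcal{Y} \to V_k$ is nowhere a submersion.

We now express this in linear terms.
Let $Q = V_k/(V \cap E_k)$.
By \eqref{eq:onto} with $j=k$ there are linear maps $F_i \colon V_i \to Q$ for $i<k$ such that
\[
V = \Bigl\{ (v_1, \dotsc, v_k) \in \bigoplus_{i} V_i : \text{the class of } v_k \text{ in } Q \text{ is } \sum_{i<k} F_i v_i \Bigr\}.
\]
For $j<k$, \eqref{eq:onto} lets us prescribe $v_k$ and set $v_i = 0$ for all $i \neq j,k$.
So every $F_j$ is surjective.
For $y_i \in \Sigma_i \cap V_i$ let $\Pi_i(y_i) \subseteq V_i$ be the linear hyperplane tangent to $\Sigma_i \cap V_i$ at $y_i$.
The failure of submersivity says that
\[
F_1 \Pi_1(y_1) + \dotsb + F_{k-1} \Pi_{k-1}(y_{k-1}) \neq Q
\]
for every choice of $y_1, \dotsc, y_{k-1}$.
Each summand has codimension at most one in $Q$, so all the summands are equal to one hyperplane $\Pi$ of $Q$.

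As $k \ge 3$, there are at least two summands, and the points $y_i$ vary independently.
Hence $\Pi$ does not depend on any of them.
Then $\Pi_i(y_i) = F_i^{-1}(\Pi)$ is constant, so $\Sigma_i \cap V_i$ is an open subset of an affine hyperplane of $V_i$.
By (E2) this forces $\dim V_i = 1$ for all $i<k$.
Exchanging the roles of the indices, we also get $\dim V_k = 1$.
But then each $\Sigma_i \cap V_i$ is a single point, which contradicts the infinitude of $\mathcal{X}$.
This completes the proof of Theorem \ref{thm:main}.

\section{Necessity of the dependence on $L$} \label{sec:Optimality}

The constant in Theorem \ref{thm:geodesics} must grow with $L$, even if we only consider large genera.
More precisely, for every $m$ there is $L$ such that, for infinitely many $g$, the space $\mathcal{M}_g$ has $m$ closed geodesics of one common length at most $L/g$.

By Agol's theorem \cite{Agol-Haken}, every closed hyperbolic $3$-manifold has a finite cover which fibers and whose fundamental group surjects onto the free group of rank two.
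Let $M = \mathbb{H}^3/\Gamma$ be an orientable nonarithmetic manifold with these two properties.
By Margulis \cite{Margulis}, $\Gamma$ has finite index $c$ in its commensurator $\Lambda \subseteq \operatorname{Isom}(\mathbb{H}^3)$.

Each generating pair of the alternating group $\mathfrak{A}_d$ gives a surjection $\Gamma \to \mathfrak{A}_d$, and the stabilizer of the first letter is a subgroup $\Gamma'$ of index $d$ in $\Gamma$.
At most $(d-1)!$ surjections give the same subgroup.
For large $d$ at least half of all pairs generate $\mathfrak{A}_d$, by \cite{Dixon}, so we obtain at least $d \cdot d!/8$ subgroups.
By Mostow rigidity, subgroups which give homeomorphic covers are conjugate in $\Lambda$, and each subgroup has at most $cd$ conjugates there.
So we can fix $d \ge 5$ for which there are $m$ pairwise nonhomeomorphic covers $M_1, \dotsc, M_m$ of this kind.

Since $\mathfrak{A}_d$ is perfect, each $\Gamma'$ surjects onto the abelianization of $\Gamma$.
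Hence a primitive fibered class $\alpha$ of $M$ pulls back to a primitive fibered class of each $M_i$.
The $m$ fibers are connected covers of degree $d$ of the fiber of $\alpha$, so they have the same genus $g$.
Their monodromies are lifts of $\phi_\alpha$, so they all have length $\ell(\alpha)$.
They are pairwise nonconjugate, because their mapping tori are not homeomorphic.

As $b_1(M) \ge 2$, we can let $\alpha$ run through infinitely many primitive classes whose rays meet a fixed compact subset of a fibered cone.
Then $g$ tends to infinity.
The product $(g-1)\ell(\alpha)$ stays bounded, since it extends to a continuous function on the cone which is homogeneous of degree zero.
This gives the required $L$.

\end{document}
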